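\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dis}{dis}
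\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{A quantitative De Giorgi theorem for\\ sets of finite perimeter in $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast sets of finite perimeter in $\RCD(K,N)$ spaces become flat under blow-up. Let $\eps_E(x,r)$ measure the distance of the space and the set $E$, seen from $x$ at scale $r$, from a Euclidean space and a half-space. We prove that the perimeter of an arbitrary Borel set is comparable to a square function of these numbers, with constants depending only on $N$ and without any non collapsing assumption. As a consequence, $\int_0^1\eps_E(x,r)^2\di r/r$ is finite almost everywhere with respect to the perimeter measure. The exponent $2$ is optimal.

The main intermediate result says that, along the boundary of a set of finite perimeter, every positive power of the deviation of the ambient space from a Euclidean space is summable over the scales.
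\end{abstract}

\tableofcontents

\section*{Introduction}

De Giorgi \cite{DG55} proved that a set of finite perimeter in $\R^n$ blows up to a half-space at almost every point with respect to its perimeter measure. The extension of this theorem to $\RCD(K,N)$ spaces $(X,\dist,\meas)$ was started by Ambrosio, Bru\`e and Semola \cite{ABS19}. From the rigidity of the $1$-Bakry-\'Emery inequality they deduced that, at $|D\chi_E|$-a.e.\ point, at least one tangent to $E$ is a Euclidean half-space. Bru\`e, Pasqualetto and Semola then proved that this tangent is unique and that the reduced boundary is rectifiable \cite{BPS23a}, and later that the dimension of the tangent is the essential dimension of $X$ \cite{BPS23b}.

These results are asymptotic. They give no rate of convergence, and no bound on the number of scales at which $E$ is not flat. In Euclidean space such bounds are the subject of quantitative rectifiability. We mention Jones' travelling salesman theorem \cite{J90}, its higher dimensional versions \cite{DS93,AS18}, and the square function estimates of \cite{T15,JTV21,FTV25}. For $\RCD$ spaces, the closest result we know is due to Hyde, Villa and Violo \cite{HVV23}: bounded Ahlfors regular $\RCD(K,N)$ spaces are uniformly rectifiable. By \cite{BHS23}, this controls the balls whose Gromov-Hausdorff distance from a Euclidean ball exceeds a fixed threshold. It concerns the measure $\meas$, and does not apply to boundaries of sets of finite perimeter.

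In this paper we prove a travelling salesman theorem for sets in arbitrary $\RCD(K,N)$ spaces. The flatness coefficient $\eps_E(x,r)$ is introduced in Definition~\ref{def:eps}. Roughly, $\eps_E(x,r)\le\delta$ means that, after rescaling by $r^{-1}$, the ball $B_{1/\delta}(x)$ is $\delta$-close to a Euclidean ball as a metric measure space, and that $E$ is $\delta$-close to a half-space in the sense of the $L^2$ height. Let $P_t$ be the heat semigroup and $I$ the Gaussian isoperimetric function. Our main result, Theorem~\ref{thm:main}, states that every Borel set $E$ in an $\RCD(-1,N)$ space satisfies
\begin{equation}\label{eq:intro1}
\Per(E)\simeq\int_X I(P_1\chi_E)\di\meas+\int_0^1\!\!\int_X\min\bigl\{\eps_E(x,r)^2,\ I(P_{r^2}\chi_E(x))\bigr\}\di\meas(x)\frac{\di r}{r^2},
\end{equation}
with constants depending only on $N$. In particular, $E$ has finite perimeter if and only if the right hand side is finite. The second entry in the minimum is a cut-off. It is of order one when both $E$ and its complement fill a definite portion of $B_r(x)$, and it discounts the singularities of $X$ that lie far from the boundary of $E$. The dimension of the Euclidean model may depend on $(x,r)$, as it must if the constants are to be uniform under collapse.

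From \eqref{eq:intro1} we obtain, in Corollary~\ref{cor:main}, a rate for the blow-up theorems of \cite{ABS19,BPS23a}:
\begin{equation}\label{eq:intro2}
\int_0^1\biggl[\eps_E(x,r)^2+\Bigl(\frac{\meas(E\cap B_r(x))}{\meas(B_r(x))}-\frac12\Bigr)^2\biggr]\frac{\di r}{r}<\infty\qquad\text{for $|D\chi_E|$-a.e.\ $x$.}
\end{equation}
Here the half-spaces can be required to have $x$ on their boundary, and the ambient space alone converges at a polynomial rate. The power $\eps_E^2$ cannot be replaced by a smaller one, even in the plane.

The proof has three parts.
\begin{itemize}
\item[1)] The reverse isoperimetric inequality of Bakry, Gentil and Ledoux shows that the quantity $(e^{2t}-1)^{-1/2}\int I(P_t\chi_E)\di\meas$ increases to $\Per(E)$ as $t\downarrow0$. In Euclidean space its local increments are comparable to the strong Gaussian asymmetry of \cite{E15,BBJ17}, which plays the role of $\eps_E^2$.
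\item[2)] We transfer this comparison to $X$ by means of harmonic charts. The error is a small power of a number $\sfa(x,r)$ that measures the flatness of the ambient space alone.
\item[3)] We prove in Theorem~\ref{thm:ambient} that \emph{every} positive power of $\sfa$ is summable along the boundary of $E$, so that the loss in the exponent does no harm. The main difficulty is collapse: a space that is almost $\R^k$ may have a small fibre, which becomes visible only at much smaller scales. We show that this fibre, if small at one place, is small everywhere, with polynomial bounds.
\end{itemize}
In the third part we use the weighted maximal function argument of \cite{BPS23a}. The control of the fibre is inspired by the rescaling theorem of Kapovitch and Wilking \cite{KW11} and by the proof of the almost splitting theorem of Cheeger and Colding \cite{CC96}. For other descriptions of the perimeter through the heat flow see \cite{MMS16}. The blow-up theorems of \cite{ABS19,BPS23a} are not used in the proofs.

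Section~\ref{sec:prel} contains the known results that we need. Section~\ref{sec:ambient} deals with the ambient space. In Section~\ref{sec:heat} we study the monotone quantity and its stability, and in Section~\ref{sec:main} we prove \eqref{eq:intro1} and \eqref{eq:intro2}. The example showing optimality is in Appendix~\ref{sec:app}. We have not tried to optimize the polynomial rate for the ambient space, and we do not know its best value.

\section{Preliminaries}\label{sec:prel}

Throughout, $(X,\dist,\meas)$ is an $\RCD(K,N)$ space with $1\le N<\infty$ and $\operatorname{supp}\meas=X$. Unless otherwise stated $K=-1$. We follow \cite[Section 1]{ABS19} for Sobolev calculus, perimeter and pointed measured Gromov-Hausdorff (pmGH) convergence, and we write $\Per(E)=\Per(E,X)$. The positive constants $C,c$ depend only on $N$ and may change from line to line. Further dependences are shown by subscripts.

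To \emph{normalize at $(x,r)$} means to replace $\dist$ by $\dist/r$ and $\meas$ by $\meas/\meas(B_r(x))$. A harmonic map $v$ is then replaced by $(v-v(x))/r$. We set
\[
h(x,r):=\frac{\meas(B_r(x))}{r},\qquad
\theta_E(x,r):=\frac{\min\{\meas(B_r(x)\cap E),\,\meas(B_r(x)\setminus E)\}}{\meas(B_r(x))},
\]
and, for a map $v:A\subset X\to\R^k$,
\[
\dis(v;A):=\sup_{y,z\in A}\bigl||v(y)-v(z)|-\dist(y,z)\bigr|.
\]
An affine function $\ell:\R^k\to\R$ is called \emph{unit} if $|\nabla\ell|=1$.

\subsection{Perimeter and heat flow}

The space $X$ is proper and geodesic. By the Bishop-Gromov inequality spheres are negligible and
\begin{equation}\label{eq:doubling}
\meas(B_R(x))\le Ce^{CR}(R/r)^N\meas(B_r(x))\qquad\text{for }0<r\le R.
\end{equation}
For $f$ of locally bounded variation and $r\le2$ we have the Poincar\'e inequality \cite{R12}
\begin{equation}\label{eq:poincare}
\inf_{b\in\R}\int_{B_r(x)}|f-b|\di\meas\le Cr\,|Df|(B_{2r}(x)).
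\end{equation}
By \cite{JLZ16}, for $t\le16$ the heat kernel satisfies
\begin{equation}\label{eq:kernel}
\frac{c}{\meas(B_{\sqrt t}(x))}e^{-\dist^2(x,y)/(3t)}\le p_t(x,y)\le\frac{C}{\meas(B_{\sqrt t}(x))}e^{-\dist^2(x,y)/(5t)},
\end{equation}
and $\sqrt t\,|\nabla p_t(x,\cdot)|$ satisfies the same upper bound. In particular, for these $t$,
\[
P_t(\dist(x,\cdot)^j)(x)\le C_jt^{j/2},\qquad \Lip(P_tf)\le Ct^{-1/2}\|f\|_\infty .
\]
The $1$-Bakry-\'Emery inequality gives $\int|\nabla P_t\chi_E|\di\meas\le e^t\Per(E)$.

Let $\Phi$ be the standard normal distribution function and let $I:=\Phi'\circ\Phi^{-1}$ on $[0,1]$. The function $I$ is concave and $\frac12$-H\"older, and $II''=-1$. Writing $u^*:=\min\{u,1-u\}$, we have
\begin{equation}\label{eq:I}
c\,u^*\le I(u)\le C_\kappa(u^*)^{1-\kappa}\qquad\text{for every }\kappa\in(0,1).
\end{equation}
The following inequality is due to Bakry, Gentil and Ledoux in the smooth case \cite{BL96,BGL15}. For $\RCD(K,\infty)$ spaces it is contained in \cite[Proposition 3.1]{DPM21}.

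\begin{theorem}
Let $\sigma(t):=\sqrt{e^{2t}-1}$. For every Borel $f:X\to[0,1]$ and $t>0$,
\begin{equation}\label{eq:BGL}
|\nabla P_tf|\le\frac{e^t}{\sigma(t)}I(P_tf)\qquad\meas\text{-a.e.}
\end{equation}
\end{theorem}

For such $f$ and concave $\Psi\in C^2([0,1])$ we also have the usual interpolation formula
\begin{equation}\label{eq:duhamel}
\Psi(P_tf)=P_{t-s}\Psi(P_sf)+\int_s^tP_{t-\tau}\bigl(|\Psi''(P_\tau f)|\,|\nabla P_\tau f|^2\bigr)\di\tau,\qquad0\le s<t.
\end{equation}
Both facts are usually stated for $f\in L^2$. They extend to our $f$ through the approximations $f\chi_{B_R(x)}$, since by the Gaussian bounds the heat flows and their gradients converge locally uniformly at positive times.

\subsection{Splitting maps and charts}

We use a pointed version of the splitting maps of \cite{CC96,BPS23a}. For $v=(v_1,\dots,v_k)$ let $\Gamma^v$ be the matrix $(\nabla v_i\cdot\nabla v_j)$.

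\begin{definition}
Let $k\ge0$, $\delta\in(0,1)$ and $r\le\delta^2$. A \emph{$\delta$-splitting map at $(x,r)$} is a harmonic map $v:B_{r/\delta}(x)\to\R^k$ such that
\[
\int_{B_{r/\delta}(x)}|\Gamma^v-\Id|\di\meas\le\delta\,\meas(B_r(x)).
\]
It is a \emph{$\delta$-chart} if also $\dis(v;B_{r/\delta}(x))\le\delta r$. We let $\sfs_k(x,r)$, respectively $\sfa_k(x,r)$, be the infimum of the $\delta$ for which a $\delta$-splitting map, respectively a $\delta$-chart, with values in $\R^k$ exists at $(x,r)$. Here $\inf\emptyset=1$. Finally, $\sfa:=\min_{0\le k\le N}\sfa_k$.
\end{definition}

These functions are positive and upper semicontinuous, and $\sfs_0(x,r)=\sqrt r$ for $r<1$. Let $\Lambda=(r+\rho+\dist(x,y))/\min\{r,\rho\}$. By \eqref{eq:doubling}, a $\delta$-splitting map or chart at $(y,\rho)$ restricts to a $C\Lambda^N\delta$-splitting map or chart at $(x,r)$, provided $C\Lambda^N\delta<1$. Hence
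\begin{equation}\label{eq:change}
\sfs_k(x,r)\le C\Lambda^N\sfs_k(y,\rho),\qquad\sfa_k(x,r)\le C\Lambda^N\sfa_k(y,\rho).
\end{equation}
Bochner's inequality with the Hessian term \cite{G18}, together with the cut-off functions of \cite[Lemma 3.1]{MN19}, gives the usual estimates. A $\delta$-splitting map at $(x,r)$ is $C$-Lipschitz on $B_{r/(4\delta)}(x)$, and for $1\le L\le1/(4\delta)$
\begin{equation}\label{eq:hessian}
r^2\int_{B_{Lr}(x)}\bigl(|\Hess v|^2+|\nabla\Gamma^v|^2\bigr)\di\meas\le C_L\,\delta\,\meas(B_r(x)).
\end{equation}
The next statement is the sequential form of the relation between splitting maps and products. It follows from the stability of harmonic functions \cite{AH18} and the splitting theorem \cite{G13}; see \cite[Section 3]{BPS23a}.

\begin{proposition}\label{prop:compact}
Let $X_i$ be $\RCD(-1,N)$ spaces, let $r_i\to0$, and assume that the spaces normalized at $(x_i,r_i)$ converge in the pmGH sense to $Y$.
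\begin{itemize}
\item[(i)] If $Y=\R^k\times Z$, then $\sfs_k(x_i,r_i)\to0$. If $Z$ is a point, then also $\sfa_k(x_i,r_i)\to0$.
\item[(ii)] If $v_i$ are $\R^k$-valued $\delta_i$-splitting maps at $(x_i,r_i)$ and $\delta_i\to0$, then $k\le N$. Moreover, along a subsequence, $Y=\R^k\times Z$ as a metric measure space and the normalized $v_i$ converge locally uniformly to the projection on $\R^k$. The factor $Z$ is a point or an $\RCD(0,N-k)$ space.
\end{itemize}
\end{proposition}

We shall also use the differentiation formulas of \cite[Theorems 1.1 and 1.3]{GT21}.

\begin{theorem}\label{thm:GT}
Let $(\mu_t)$ be the $W_2$-geodesic between two compactly supported probability measures with bounded densities, and let $\nabla\phi_t$ be its velocity. For $f\in H^{2,2}(X)$, the function $t\mapsto\int f\di\mu_t$ is of class $C^2$. Its first and second derivatives are $\int\nabla f\cdot\nabla\phi_t\di\mu_t$ and $\int\Hess f(\nabla\phi_t,\nabla\phi_t)\di\mu_t$.
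\end{theorem}

\section{Flatness of the ambient space along sets of finite perimeter}\label{sec:ambient}

The aim of this section is the following estimate.

\begin{theorem}\label{thm:ambient}
For every $\theta>0$, every $p>0$ and every Borel set $E\subset X$,
\[
\int_0^1\int_{\{\theta_E(\cdot,r)\ge\theta\}}\sfa(x,r)^p\di\meas(x)\frac{\di r}{r^2}\le C_{\theta,p}\Per(E).
\]
\end{theorem}

We may assume that $\Per(E)<\infty$. Put $\gamma:=1/(2N+3)$ and
\[
\G_k(r):=\{y\in X:\ \sfs_k(y,\rho)\le(\rho/r)^\gamma\ \text{ for all }\rho\le r\}.
\]
To each ball that is split by $E$ we shall attach a subset of some $\G_k$ which carries a definite amount of perimeter. We then estimate how often a given point is used. The first lemma is a variant of the propagation argument of \cite{BPS23a}.

\begin{lemma}\label{lem:propagation}
For every $\theta>0$ there is $\delta=\delta(N,\theta)>0$ with the following property. If $\theta_E(x,r)\ge\theta$ and $\sfs_k(x,r)<\delta$, then there is a Borel set $A\subset B_{2r}(x)\cap\G_k(r)$ with $\Per(E,A)\ge c\,\theta\,h(x,r)$.
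\end{lemma}

\begin{proof}
Let $v$ be a $\delta$-splitting map at $(x,r)$ and let $\Gamma=\Gamma^v$. Call a ball $B_\rho(y)$, with $y\in B_{2r}(x)$ and $\rho\le2r$, \emph{bad} if
\[
r\int_{B_\rho(y)}|\nabla\Gamma|^2\di\meas>\sqrt\delta\,h(y,\rho).
\]
Choose disjoint bad balls $B_{\rho_i}(y_i)$ such that the balls $B_{5\rho_i}(y_i)$ cover all bad balls, and set $A:=B_{2r}(x)\setminus\bigcup_iB_{5\rho_i}(y_i)$. By \eqref{eq:hessian},
\[
\sum_ih(y_i,\rho_i)\le C\sqrt\delta\,h(x,r).
\]

Let $\psi_i:X\to[0,1]$ be $\rho_i^{-1}$-Lipschitz, equal to $1$ on $B_{5\rho_i}(y_i)$ and to $0$ outside $B_{6\rho_i}(y_i)$. The function $\psi=\max_{i\le n}\psi_i$ satisfies $\int(|\nabla\psi|+\psi/r)\di\meas\le C\sqrt\delta\,h(x,r)$. Applying \eqref{eq:poincare} to $(1-\psi)\chi_E$ we get
\[
\theta\,h(x,r)\le C\Per\Bigl(E,B_{2r}(x)\setminus\bigcup_{i\le n}B_{5\rho_i}(y_i)\Bigr)+C\sqrt\delta\,h(x,r).
\]
For small $\delta$, letting $n\to\infty$ gives the lower bound on $\Per(E,A)$.

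Now let $y\in A$, and for $R\le r$ let $\Gamma_R$ be the mean of $\Gamma$ on $B_R(y)$. Since $B_{2R}(y)$ is not bad, \eqref{eq:poincare} gives
\[
\fint_{B_R(y)}|\Gamma-\Gamma_R|\di\meas\le C\delta^{1/4}(R/r)^{1/2}.
\]
Summing over dyadic radii we find $|\Gamma_R-\Id|\le C\delta^{1/4}$. Given $\rho<r$, take $\eta=(\rho/r)^\gamma$ and $R=\rho/\eta=\eta^{2N+2}r$. The harmonic map $w=\Gamma_R^{-1/2}v$ satisfies
\[
\int_{B_R(y)}|\Gamma^w-\Id|\di\meas\le C\delta^{1/4}\eta^{N+1}\meas(B_R(y))\le C\delta^{1/4}\eta\,\meas(B_\rho(y)).
\]
Also $\rho\le\eta^2$. For small $\delta$ the map $w$ is therefore $\eta$-splitting at $(y,\rho)$, and $y\in\G_k(r)$.
\end{proof}

If a ball is split by $E$ and is not flat, one more Euclidean direction can be found close to the boundary of $E$.

\begin{lemma}\label{lem:onemore}
For all $\theta,\epsilon,\eta>0$ there is $\tau>0$, depending only on these numbers and on $N$, with the following property. If $\theta_E(x,r)\ge\theta$, $\sfa(x,r)\ge\epsilon$ and $\sfs_k(x,r)\le\tau$, then there are $y\in B_{3r}(x)$ and $\rho\in[\tau r,r]$ such that
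\[
\theta_E(y,\rho)\ge\theta/2\qquad\text{and}\qquad\sfs_{k+1}(y,\rho)<\eta.
\]
\end{lemma}

\begin{proof}
Suppose that $(X_i,x_i,r_i,E_i)$ are counterexamples with $\tau_i\to0$, and normalize at $(x_i,r_i)$. Along a subsequence $k$ is constant, the spaces converge to $(Y,\mu,\bar y)$, and $\chi_{E_i}\meas_i\rightharpoonup g\mu$ with $0\le g\le1$. By Proposition~\ref{prop:compact}, $Y=\R^k\times Z$ and $Z$ is not a point. In particular the sets $\R^k\times\{z\}$ are negligible.

The mean of $g$ on $B_1(\bar y)$ lies in $[\theta,1-\theta]$. Hence $g$ has Lebesgue points $y',y''\in B_1(\bar y)$, with different projections on $Z$, such that $g(y')\ge\theta$ and $g(y'')\le1-\theta$. Let $\xi:[0,l]\to Y$ be a unit speed geodesic from $y'$ to $y''$, and let $F_\rho(s)$ be the mean of $g$ on $B_\rho(\xi(s))$. The function $F_\rho$ is continuous. For fixed $j$ we have $F_\rho(j\rho)\to g(y')$ and $F_\rho(l-j\rho)\to g(y'')$ as $\rho\to0$. So there are $\rho_j\to0$ and $s_j\in[j\rho_j,l-j\rho_j]$ with
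\[
2\theta/3\le F_{\rho_j}(s_j)\le1-2\theta/3.
\]
A subsequence of the normalizations of $Y$ at $(\xi(s_j),\rho_j)$ converges to a space $\R^k\times Z'$. The projection of $\xi$ on $Z$ is a nonconstant geodesic, so it produces a line in $Z'$. By the splitting theorem, the limit splits off $\R^{k+1}$.

Choose $i_j$ very large and $y_j\in B_3(x_{i_j})$ very close to $\xi(s_j)$. Then $\tau_{i_j}\le\rho_j$ and $\theta_{E_{i_j}}(y_j,\rho_j)\ge\theta/2$, and the normalizations of $X_{i_j}$ at $(y_j,\rho_j)$ converge to $\R^k\times Z'$. Proposition~\ref{prop:compact}(i) gives a contradiction.
\end{proof}

The next proposition treats the flat balls. Its two error terms come from the splitting defect inherited from larger scales and from a fibre that may appear at smaller ones.

\begin{proposition}\label{prop:collapse}
There is $\epsilon_0=\epsilon_0(N)>0$ such that, if $r_2\le r_1\le1$, $z\in\G_k(r_1)$ and $\sfa_k(z,r_2)\le\epsilon_0$, then
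\[
\sfa_k(z,r)\le C\Bigl(\frac r{r_1}+\frac{r_2}r\Bigr)^c\qquad\text{for all }r\in[r_2,r_1].
\]
\end{proposition}

We need two lemmas. In both, $v$ is a $\delta$-splitting map at $(z,r)$ with values in $\R^k$, and we normalize at $(z,r)$. In particular $v(z)=0$.

\begin{lemma}\label{lem:taylor}
Let $L\ge1$ and $\delta\le1/(16L)$. For every $y'\in B_L(z)$ and every $i$,
\[
\int_{B_L(z)}\Bigl|\tfrac12\nabla\dist^2(\cdot,y')\cdot\nabla v_i-v_i+v_i(y')\Bigr|\di\meas\le C_L\,\delta^{1/(2N+2)}.
\]
\end{lemma}

\begin{proof}
Let $A\subset B_L(z)$ have positive measure, and let $(\mu_t)$ be the geodesic from $\chi_A\meas/\meas(A)$ to the Dirac mass at $y'$. It is supported in $\overline B_{2L}(z)$, its speed is pointwise at most $2L$, and its initial velocity is $-\frac12\nabla\dist^2(\cdot,y')$. By the measure contraction property \cite{R12}, $\mu_t\le C_L(1-t)^{-N}\meas/\meas(A)$.

After multiplication by a cut-off function, $v_i$ belongs to the domain of the Laplacian, hence to $H^{2,2}(X)$. Let $F(t)=\int v_i\di\mu_t$ and $\tau\in(0,1)$. Theorem~\ref{thm:GT} and \eqref{eq:hessian} give
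\[
|F''|\le C_L\tau^{-N}\sqrt\delta/\meas(A)\qquad\text{on }[0,1-\tau].
\]
Moreover $|F(1-\tau)-v_i(y')|\le C_L\tau$ and $|F'(0)|\le C_L$. By Taylor's formula,
\[
\Bigl|\int_A\Bigl(\tfrac12\nabla\dist^2(\cdot,y')\cdot\nabla v_i-v_i+v_i(y')\Bigr)\di\meas\Bigr|\le C_L\bigl(\tau+\tau^{-N}\sqrt\delta\bigr).
\]
Take $\tau=\delta^{1/(2N+2)}$, and take for $A$ the sets where the integrand is positive or negative.
\end{proof}

\begin{lemma}\label{lem:distortion}
There is $L_0=L_0(N)$ such that the following holds for $0<\lambda\le c$ and $\delta\le\lambda^{(2N+2)^2}$. If
\begin{equation}\label{eq:proper}
|v(y)|\ge\dist(y,z)/2\qquad\text{whenever }\lambda\le\dist(y,z)\le L_0,
\end{equation}
then $\dis(v;B_1(z))\le C\lambda^{1/(2N+1)}$.
\end{lemma}

\begin{proof}
If $k=0$ the assumption gives $\diam X\le2\lambda$, so let $k\ge1$. Let $C_1$ be the Lipschitz bound for splitting maps and set $L_0=4(C_1+2)$. Choose $g\in C_c^\infty(B_\lambda(0);[0,1])$ with $g=1$ on $B_{\lambda/2}(0)$ and $|\nabla g|\le C/\lambda$. For $|a|\le C_1+1$ set
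\[
g_a:=g(v-a)\,\chi_{B_{L_0}(z)}.
\]
By \eqref{eq:proper}, $g_a$ is supported in $\overline B_{L_0/2}(z)$, and $g_0$ is supported in $\overline B_{2\lambda}(z)$. If $F$ is Lipschitz on $B_{L_0}(z)$, harmonicity gives $\int\nabla(g_aF)\cdot\nabla v_i\di\meas=0$. Therefore
\begin{equation}\label{eq:transport}
\Bigl|\partial_{a_i}\int g_aF\di\meas\Bigr|\le\int g_a|\nabla F\cdot\nabla v_i|\di\meas+C\|F\|_\infty\,\delta/\lambda .
\end{equation}
Take first $F=1$. Then $\int g_a\di\meas$ is constant in $a$ up to $C\delta/\lambda$, and its integral with respect to $a$ is at most $C\lambda^k$. Hence $\int g_0\di\meas\le C\lambda^k$.

Now define
\[
f(y,y'):=\dist^2(y,y')-|v(y)-v(y')|^2,\qquad T(a,b):=\iint g_a(y)g_b(y')|f(y,y')|\di\meas(y)\di\meas(y').
\]
By Lemma~\ref{lem:taylor}, for all $y'\in B_{L_0}(z)$,
\[
\int_{B_{L_0}(z)}|\nabla f(\cdot,y')\cdot\nabla v_i|\di\meas\le C\delta^{1/(2N+2)}\le C\lambda^{2N+2}.
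\]
Using \eqref{eq:transport} with $F=|f(\cdot,y')|$, and the symmetry of $f$, we get $|\nabla T|\le C\lambda^{2N+2}$. Since $|f|\le C\lambda^2$ on $\overline B_{2\lambda}(z)^2$, we also have $T(0,0)\le C\lambda^{2k+2}$. It follows that $T(a,b)\le C\lambda^{2k+2}$ for all $a,b$. Integrating in $a$ and $b$ gives
\[
\iint_{B_1(z)^2}|f|\di\meas\di\meas\le C\lambda^2.
\]
The function $f$ is $C$-Lipschitz on $B_1(z)^2$. If $s$ is the supremum of $|f|$ there, \eqref{eq:doubling} shows that the last integral is at least $cs^{2N+1}$. We conclude because $\dis(v;B_1(z))\le\sqrt s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
\textbf{Step 1.} Fix $\epsilon_0\le1/5$ so small that, for $k\le N$, the set $\{0,e_1/2,\dots,e_{k+1}/2\}\subset\R^{k+1}$ admits no map to $\R^k$ with distortion at most $3\epsilon_0$. Set $\Lambda=2/\epsilon_0$ and $L=\Lambda/\epsilon_0$. We claim that there is $\delta_0=\delta_0(N)\le1/L$ such that
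\begin{equation}\label{eq:star}
\sfa_k(z,\rho)\le\epsilon_0\ \text{ and }\ v\text{ is $\delta_0$-splitting at $(z,\rho)$}\quad\Longrightarrow\quad\dis(v;B_{L\rho}(z))\le2\rho,
\end{equation}
where $v$ has values in $\R^k$. Indeed, by Proposition~\ref{prop:compact}(ii), a sequence of normalized counterexamples would converge to the projection $\R^k\times Z\to\R^k$. The choice of $\epsilon_0$ forces $\diam Z\le1$. The projection then has distortion at most $1$, a contradiction.

The map $v$ in \eqref{eq:star} is an $\epsilon_0$-chart at $(z,\Lambda\rho)$. Since $z\in\G_k(r_1)$, a $\delta_0$-splitting map at $(z,\rho)$ exists for all $\rho\le c_0r_1$, where $c_0=c_0(N)$. By induction on $j\ge0$,
\begin{equation}\label{eq:upward}
\sfa_k(z,\Lambda^jr_2)\le\epsilon_0\qquad\text{whenever }\Lambda^jr_2\le c_0r_1.
\end{equation}

\textbf{Step 2.} We may assume that $\omega:=r/r_1+r_2/r$ is small. Let $\kappa\in(0,1/2)$ be a constant to be chosen and set $R=\omega^{-\kappa}r$. Then $R\le\omega^{1/2}r_1$ and $r_2\le\omega R$. There is a $\delta$-splitting map $v$ at $(z,R)$ with $\delta=2\omega^{\gamma/2}$. Put $\lambda=\delta^{1/(2N+2)^2}$.

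Let $y$ be such that $d:=\dist(y,z)\in[\lambda R,L_0R]$. As $\omega$ is small, there is $\rho=\Lambda^jr_2$, $j\ge0$, with $d/(4\Lambda)<\rho\le d/4$, and $\rho\le c_0r_1$. The map $v$ is $C\lambda^{-N}\delta$-splitting, hence $\delta_0$-splitting, at $(z,\rho)$. By \eqref{eq:upward} and \eqref{eq:star},
\[
|v(y)-v(z)|\ge d-2\rho\ge d/2.
\]
Lemma~\ref{lem:distortion} now gives $\dis(v;B_R(z))\le C\omega^{c_1}R$, with $c_1>0$ independent of $\kappa$. Moreover
\[
\int_{B_R(z)}|\Gamma^v-\Id|\di\meas\le C\omega^{\gamma/2-\kappa N}\meas(B_r(z)),\qquad r\le\omega\le\omega^{2\kappa}.
\]
If $\kappa=\kappa(N)$ is small enough, $v$ is therefore an $\omega^\kappa$-chart at $(z,r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ambient}]
For each dyadic radius $r\le2$ fix a maximal $r/2$-separated set, and consider the balls of radius $r$ centred at its points. Every ball with radius in $(r/4,r/2]$ lies in one of them. For such a ball $B=B_{r_B}(x_B)$ write $h(B)=h(x_B,r_B)$, and similarly for $\theta_E$, $\sfs_k$ and $\sfa_k$. By \eqref{eq:doubling} and \eqref{eq:change}, after replacing $\theta$ by $c\theta$, it suffices to prove
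\begin{equation}\label{eq:discrete}
\sum_{B:\ \theta_E(B)\ge\theta}\sfa(B)^p\,h(B)\le C_{\theta,p}\Per(E).
\end{equation}
By \eqref{eq:poincare} and bounded overlap, each radius contributes at most $C_\theta\Per(E)$.

Let $\eta=\delta(N,\theta/2)$ be given by Lemma~\ref{lem:propagation}. Fix $\epsilon\le\eta$ such that $\sfa_k(B)<\epsilon$ implies $\sfa_k(z,r_B)\le\epsilon_0$ for all $z\in B_{2r_B}(x_B)$. Let $\tau$ be given by Lemma~\ref{lem:onemore}, and decrease it so that $\sfs_k>\tau$ for $k>N$. We may discard the balls with $r_B>\tau^2$.

\emph{Balls with $\sfa(B)\ge\epsilon$.} Let $k$ be the largest integer with $\sfs_k(B)\le\tau$. Lemmas~\ref{lem:onemore} and~\ref{lem:propagation} give a Borel set
\[
A_B\subset B_{5r_B}(x_B)\cap\G_{k+1}(\tau r_B)\qquad\text{with}\qquad h(B)\le C_\theta\Per(E,A_B).
\]
Suppose that $B$ and $B'$ have the same $k$, that $r_{B'}\le\tau r_B$, and that $A_B\cap A_{B'}\ne\emptyset$. By \eqref{eq:change},
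\[
\tau<\sfs_{k+1}(B')\le C\bigl(r_{B'}/(\tau r_B)\bigr)^\gamma,
\]
so $r_{B'}\ge c_\theta r_B$. Thus each point lies in at most $C_\theta$ of the sets $A_B$, and these balls contribute at most $C_\theta\Per(E)$ to \eqref{eq:discrete}.

\emph{Balls with $\sfa(B)<\epsilon$.} Fix $k$ and consider those with $\sfa(B)=\sfa_k(B)$. Lemma~\ref{lem:propagation} gives $A_B\subset B_{2r_B}(x_B)\cap\G_k(r_B)$ with $h(B)\le C_\theta\Per(E,A_B)$. For any finite family of such balls,
\[
\sum_B\sfa(B)^ph(B)\le C_{\theta,p}\int_X\ \sum_{B:\,z\in A_B}\sfa_k(z,r_B)^p\di|D\chi_E|(z).
\]
Given $z$, let $r_1$ and $r_2$ be the largest and the smallest radius in the inner sum. Then $z\in\G_k(r_1)$ and $\sfa_k(z,r_2)\le\epsilon_0$. Each dyadic radius occurs at most $C$ times, so Proposition~\ref{prop:collapse} bounds the inner sum by $C_p$. This proves \eqref{eq:discrete}.
\end{proof}

\section{Monotonicity and stability results for the heat flow of a set}\label{sec:heat}

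In this section $E\subset X$ is any Borel set and $u_t:=P_t\chi_E$. We set
\[
M(t):=\frac1{\sigma(t)}\int_XI(u_t)\di\meas,\qquad D_t:=P_tI(u_t)-\frac{\sigma(t)}{\sigma(2t)}I(u_{2t}).
\]
If $M$ is finite, then
\begin{equation}\label{eq:DM}
\int_XD_t\di\meas=\sigma(t)\bigl(M(t)-M(2t)\bigr).
\end{equation}

\begin{proposition}\label{prop:monotone}
We have $0\le D_t\le I(u_{2t})$. The function $M$ is nonincreasing, $\sigma M$ is nondecreasing, and $M(t)\to\Per(E)\in[0,\infty]$ as $t\downarrow0$.
\end{proposition}

\begin{proof}
Let $s<t$. Jensen's inequality gives $P_{t-s}I(u_s)\le I(u_t)$. Next let $f=\epsilon+(1-2\epsilon)\chi_E$ and $F(\tau)=P_{t-\tau}I(P_\tau f)$. By \eqref{eq:duhamel} and \eqref{eq:BGL},
\[
F'(\tau)=P_{t-\tau}\Bigl(\frac{|\nabla P_\tau f|^2}{I(P_\tau f)}\Bigr)\le\frac{e^{2\tau}}{\sigma(\tau)^2}F(\tau)=\frac{\sigma'(\tau)}{\sigma(\tau)}F(\tau).
\]
Letting $\epsilon\to0$ we obtain $I(u_t)/\sigma(t)\le P_{t-s}I(u_s)/\sigma(s)$. These two inequalities prove all the claims except the last one.

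By \eqref{eq:BGL} we also have $F'(\tau)\le e^\tau\sigma(\tau)^{-1}P_{t-\tau}|\nabla u_\tau|$, while $F(0)=I(\epsilon)$. We integrate in $\tau$, let $\epsilon\to0$ and integrate on $X$. This gives
\[
\int_XI(u_t)\di\meas\le\Per(E)\int_0^t\frac{e^{2\tau}}{\sigma(\tau)}\di\tau=\sigma(t)\Per(E).
\]
Conversely, $\int|\nabla u_t|\di\meas\le e^tM(t)$ by \eqref{eq:BGL}, and $u_t\to\chi_E$ in $L^1_{\rm loc}$. Hence $\Per(E)\le\lim_{t\downarrow0}M(t)$.
\end{proof}

We now put Theorem~\ref{thm:ambient} in a form that includes the tails of $u_t$ and does not assume finite perimeter. Let
\[
S_s:=\{1/4\le u_s\le3/4\},\qquad\overline M(t):=\int_0^t\Bigl(\frac st\Bigr)^{1/4}M(s)\frac{\di s}s .
\]
Note that $M(t)\le\overline M(t)\le4\Per(E)$, and that $\meas(S_s)\le C\sqrt s\,M(s)$ for $s\le1$.

\begin{proposition}\label{prop:error}
There is $\kappa=\kappa(N)\in(0,1/2)$ such that, for $t\le1$ and $0\le p\le\kappa$,
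\begin{equation}\label{eq:tails}
\int_X(u_t^*)^{1-\kappa}\sfa(\cdot,\sqrt t)^p\di\meas\le C\int_0^t\Bigl(\frac ts\Bigr)^{1/4}\int_{S_s}\sfa(\cdot,\sqrt s)^p\di\meas\,\frac{\di s}s .
\end{equation}
Moreover, for $t_0\le1$ and $0<p\le\kappa$,
\begin{equation}\label{eq:error}
\int_{t_0}^1\int_X(u_t^*)^{1-\kappa}\sfa(\cdot,\sqrt t)^p\di\meas\,\frac{\di t}{t^{3/2}}\le C_p\,\overline M(t_0).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} By the upper bound in \eqref{eq:kernel}, there are $L\ge1$ and $\theta>0$, depending only on $N$, such that
\begin{equation}\label{eq:Stheta}
\theta_E(y,L\sqrt s)\ge\theta\qquad\text{for all }y\in S_s,\ s\le1.
\end{equation}
Choose a concave $\Psi\in C^2([0,1])$ with $\Psi(u)=u^*$ outside $(1/4,3/4)$. Since $|\nabla u_s|^2\le C/s$, formula \eqref{eq:duhamel} gives
\[
u_t^*(x)\le2\Psi(u_t(x))\le C\int_0^t\int_{S_s}p_{t-s}(x,y)\di\meas(y)\frac{\di s}s .
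\]
For $y\in S_s$ and $s\le t$ set $W=(t/s)^{N/2}e^{C\dist^2(x,y)/t}$. By \eqref{eq:Stheta}, \eqref{eq:doubling} and the lower bound in \eqref{eq:kernel}, we have $u_t^*(x)\ge c/W$. By \eqref{eq:change}, $\sfa(x,\sqrt t)\le CW\sfa(y,\sqrt s)$. Therefore
\[
u_t^*(x)^{1-\kappa}\sfa(x,\sqrt t)^p\le C\int_0^t\int_{S_s}W^{2\kappa}\sfa(y,\sqrt s)^p\,p_{t-s}(x,y)\di\meas(y)\frac{\di s}s .
\]
Fix $\kappa$ such that $W^{2\kappa}\le(t/s)^{1/4}e^{\dist^2(x,y)/(10t)}$. Integrating in $x$ and using \eqref{eq:kernel} we get \eqref{eq:tails}.

\textbf{Step 2.} We claim that, for $p>0$,
\begin{equation}\label{eq:truncated}
\int_{t_0}^1\int_{S_s}\sfa(\cdot,\sqrt s)^p\di\meas\,\frac{\di s}{s^{3/2}}\le C_pM(t_0).
\end{equation}
By the coarea formula and \eqref{eq:BGL}, some set $F=\{u_{t_0}>\lambda\}$ with $\lambda\in(1/3,2/3)$ satisfies $\Per(F)\le CM(t_0)$. By the symmetry of the heat kernel and Proposition~\ref{prop:monotone},
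\[
\meas(E\Delta F)\le3\int_X|\chi_E-u_{t_0}|\di\meas=6\int_Xu_{t_0/2}(1-u_{t_0/2})\di\meas\le C\sqrt{t_0}\,M(t_0).
\]
The times $s>L^{-2}$ contribute at most $CM(t_0)$ to \eqref{eq:truncated}. For the other times, \eqref{eq:Stheta} shows that each $y\in S_s$ satisfies
\[
\theta_F(y,L\sqrt s)\ge\theta/2\qquad\text{or}\qquad\fint_{B_{L\sqrt s}(y)}\chi_{E\Delta F}\di\meas\ge\theta/2.
\]
Points of the first kind contribute at most $C_p\Per(F)$, by Theorem~\ref{thm:ambient} and \eqref{eq:change}. By Fubini's theorem and doubling, for each $s$ the points of the second kind form a set of measure at most $C\meas(E\Delta F)$. They contribute at most $Ct_0^{-1/2}\meas(E\Delta F)$. This proves the claim.

Finally we integrate \eqref{eq:tails} against $t^{-3/2}\di t$ on $(t_0,1)$ and exchange the integrals. The part with $s\ge t_0$ is controlled by \eqref{eq:truncated}. The part with $s<t_0$ is at most
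\[
C\int_0^{t_0}(st_0)^{-1/4}\meas(S_s)\frac{\di s}s\le C\,\overline M(t_0).\qedhere
\]
\end{proof}

Next we compute $D_t$ in the Euclidean case. Let $Q_t$ be the heat semigroup of $\R^k$. For a Borel function $f:\R^k\to[0,1]$ set
\[
\widetilde D_t:=Q_t\bigl(I(Q_tf)\bigr)(0)-\tfrac1{\sqrt2}I\bigl(Q_{2t}f(0)\bigr),\qquad b_s(q):=\inf_{\ell\text{ unit}}Q_s(\ell^+-f\ell)(q),
\]
the latter only when $k\ge1$. The function $\ell^+-f\ell$ is nonnegative. For $f=\chi_E$ it equals $\chi_{E\Delta\{\ell>0\}}|\ell|$, and $b_s$ is then the strong asymmetry of \cite{E15,BBJ17}, up to normalization.

\begin{lemma}\label{lem:euclid}
For $1\le k\le N$ we have $c\,\widetilde D_{1/2}\le b_1(0)\le C\widetilde D_2$.
\end{lemma}

\begin{proof}
We may assume that $f_s:=Q_sf$ takes values in $(0,1)$. Write $\ell(y)=e\cdot(y-q)+\sqrt{2s}\,\alpha$ with $|e|=1$. Then
\[
Q_s(\ell^+-f\ell)(q)=\sqrt{2s}\bigl(\Phi'(\alpha)+\alpha\Phi(\alpha)-\alpha f_s(q)\bigr)-2s\,e\cdot\nabla f_s(q).
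\]
The minimum in $\alpha$ is attained when $\Phi(\alpha)=f_s(q)$. Hence
\begin{equation}\label{eq:bs}
0\le b_s=\sqrt{2s}\,I(f_s)-2s|\nabla f_s|.
\end{equation}
It follows that $w_s=I(f_s)/\sqrt{2s}$ satisfies
\[
(\Delta-\partial_s)w_s=\frac{I(f_s)^2-2s|\nabla f_s|^2}{(2s)^{3/2}I(f_s)}\in\Bigl[\frac{b_s}{4s^2},\frac{b_s}{2s^2}\Bigr].
\]
Since $\widetilde D_t=\sqrt{2t}\,(Q_tw_t-w_{2t})(0)$, the number $\widetilde D_t$ is comparable to $t^{-3/2}\int_t^{2t}Q_{2t-s}b_s(0)\di s$.

For $t=1/2$ we use $Q_{1-s}b_s\le b_1$, which is clear from the definition of $b_s$. For $t=2$ we note that, if $s\in[2,4]$ and $|q|\le1$, the kernel of $Q_s$ at $q$ is at least $c$ times the kernel of $Q_1$ at $0$. Thus $b_s(q)\ge c\,b_1(0)$ for these $s$ and $q$.
\end{proof}

The last result of this section compares $X$ with $\R^k$ through a chart, with polynomial errors. We write $\|g\|=\|g\|_\infty+\Lip g$.

\begin{lemma}\label{lem:transfer}
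Let $v$ be an $\R^k$-valued $\delta$-chart at $(x,r)$, with $\delta\le c$. Normalize at $(x,r)$, and extend $v$ from $U=B_{1/(4\delta)}(x)$ to a $C$-Lipschitz map on $X$.
\begin{itemize}
\item[(i)] If $k\ge1$, there is $\vartheta>0$ such that, for $1\le R\le1/(16\delta)$ and every $1$-Lipschitz $g$ supported in $B_R(0)$,
\[
\Bigl|\vartheta\int_Ug\circ v\di\meas-\int_{\R^k}g\Bigr|\le CR^{N+2}\delta.
\]
\item[(ii)] For every bounded Lipschitz $g$ we have $|P_1(g\circ v)(x)-Q_1g(0)|\le C\|g\|\delta^c$.
\item[(iii)] There is $f:\R^k\to[0,1]$ such that
\[
|u_1(x)-Q_1f(0)|+|D_{1/2}(x)-\widetilde D_{1/2}|+|D_2(x)-\widetilde D_2|\le C\delta^c
\]
and, if $k\ge1$,
\[
\Bigl|\inf_{\ell\text{ unit}}P_1\bigl(\chi_{E\Delta\{\ell\circ v>0\}}|\ell\circ v|\bigr)(x)-b_1(0)\Bigr|\le C\delta^c .
\]
Here $u_t$ and $D_t$ stand for the functions $u_{tr^2}$ and $D_{tr^2}$ of the original space.
\end{itemize}
\end{lemma}

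\begin{proof}
(i) If $g$ is smooth and supported in $B_{1/(8\delta)}(0)$, then $g\circ v|_U$ has compact support in $U$. Harmonicity gives $|\int_U(\partial_ig)\circ v\di\meas|\le C\delta\Lip g$. So a translation of a Lipschitz $g$ by a vector $a$ changes $\int_Ug\circ v\di\meas$ by at most $C\delta|a|\Lip g$, as long as the support stays in that ball.

Fix an even smooth probability density $g_0$ supported in $B_3(0)$ and positive on $\overline B_2(0)$. Set $\vartheta^{-1}=\int_Ug_0\circ v\di\meas\ge c$. Viewing $g*g_0$ as an average of translates of $g$, we see that $\int_U(g*g_0)\circ v\di\meas$ is within $C\delta$ of $\int_Ug\circ v\di\meas$. Viewing it as a superposition of translates of $g_0$, we see that the same number is within $C\delta R\int|g|\le CR^{N+2}\delta$ of $\vartheta^{-1}\int g$.

(ii) Put $\eta=\delta^{1/(2N)}$ and $\langle y\rangle=1+\dist(x,y)$. We prove the stronger estimate
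\begin{equation}\label{eq:heatcomp}
|P_t(g\circ v)(y)-Q_tg(v(y))|\le C\|g\|\,\eta\,\langle y\rangle\qquad\text{for all }y\in X,\ t\le4.
\end{equation}
We may assume that $y\in B_{1/(16\delta)}(x)$. Suppose first that $|g|+|\nabla g|+|\nabla^2g|\le1$. Let $\psi$ be a cut-off function supported in $U$ and equal to $1$ on $B_{1/(8\delta)}(x)$, with $|\nabla\psi|^2+|\Delta\psi|\le C\delta^2$. Since $v$ is harmonic, the chain rule gives
\[
\bigl|(\Delta-\partial_s)\bigl(\psi\,(Q_sg)\circ v\bigr)\bigr|\le C(\zeta+\delta),\qquad\zeta:=|\Gamma^v-\Id|\,\chi_U.
\]
We have $\zeta\le C$ and $\int\zeta\di\meas\le\delta$. By \eqref{eq:kernel} and \eqref{eq:doubling},
\[
P_s\zeta(y)\le C\min\{1,\delta\langle y\rangle^Ns^{-N/2}\}\le C\eta^2\langle y\rangle s^{-1/2}.
\]
Also $P_t(1-\psi)(y)\le C\delta$. Duhamel's formula therefore bounds the left hand side of \eqref{eq:heatcomp} by $C\eta^2\langle y\rangle$. For general $g$, mollification at scale $\eta$ gives \eqref{eq:heatcomp}.

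(iii) The function $u_\eta$ is $L$-Lipschitz with $L=C\eta^{-1/2}$. Define
\[
f(q):=\min\Bigl\{1,\ \inf_{y\in U}\bigl(u_\eta(y)+L|q-v(y)|\bigr)\Bigr\}.
\]
Then $\Lip f\le L$. Since $v$ is a chart, $|f\circ v-u_\eta|\le L\delta$ on $U$, and so $|f\circ v-u_\eta|\le C\sqrt\eta\,\langle\cdot\rangle$ on $X$. For bounded Lipschitz $g$ we also have $|P_\eta(\chi_E\,g\circ v)-u_\eta\,g\circ v|\le C\|g\|\sqrt\eta$. We apply $P_{t-\eta}$, use \eqref{eq:heatcomp} for the function $fg$, and replace $Q_{t-\eta}$ by $Q_t$. This gives
\begin{equation}\label{eq:setcomp}
|P_t(\chi_E\,g\circ v)(y)-Q_t(fg)(v(y))|\le C\|g\|\sqrt\eta\,\langle y\rangle\qquad\text{for all }y\in X,\ t\in[1/2,4].
\end{equation}
Take $g=1$. Since $I$ is $\frac12$-H\"older, $|I(u_t)-I(Q_tf)\circ v|\le C\eta^{1/4}\langle\cdot\rangle$. By \eqref{eq:bs} and the boundedness of $II'$, the function $I(Q_tf)$ is $C$-Lipschitz, so \eqref{eq:heatcomp} applies to it. Finally $\sigma(tr^2)/\sigma(2tr^2)=2^{-1/2}+O(\delta)$. These facts give the first estimate in (iii).

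For the second, recall that $\chi_{E\Delta\{\ell\circ v>0\}}|\ell\circ v|=(\ell\circ v)^+-\chi_E\,\ell\circ v$. Let $R\ge1$. If $\ell_0$ is linear and unit, then
\[
P_1\bigl((|\ell_0\circ v|-R)^+\bigr)(x)+Q_1\bigl((|\ell_0|-R)^+\bigr)(0)\le C/R.
\]
Replacing $\ell_0\pm A$, with $A>R$, by $\ell_0\pm R$ increases $\ell^+-\lambda\ell$ by at most $(|\ell_0|-R)^+$, for any $\lambda\in[0,1]$. Up to an error $C/R$, we may thus restrict both infima to $|\ell(0)|\le R$, and then truncate $\ell$ at $\pm2R$. By \eqref{eq:heatcomp} and \eqref{eq:setcomp}, the two infima differ by at most $C(R\sqrt\eta+1/R)$. Take $R=\eta^{-1/4}$.
\end{proof}

\section{Quantitative tangents to sets of finite perimeter}\label{sec:main}

We begin with the definition of the flatness coefficients.

\begin{definition}\label{def:eps}
Let $E\subset X$ be a Borel set and $\delta\in(0,1/4)$. Normalize at $(x,r)$ and let $B=B_{1/\delta}(x)$. A \emph{$\delta$-approximation of $E$ at $(x,r)$} consists of a Borel map $\varphi:B\to\R^k$, for some $1\le k\le N$, and a unit affine function $\ell$ on $\R^k$, such that:
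\begin{itemize}
\item[(a)] $\dis(\varphi;B)\le\delta$, $\bigl||\varphi|-\dist(x,\cdot)\bigr|\le\delta$ on $B$, and every point of $B_{1/(2\delta)}(0)$ is within distance $\delta$ of a point of $\varphi(B)$;
\item[(b)] there is $\vartheta>0$ such that $\bigl|\vartheta\int_Bg\circ\varphi\di\meas-\int_{\R^k}g\bigr|\le\delta^2$ for every $1$-Lipschitz $g$ supported in $B_{1/(2\delta)}(0)$;
\item[(c)] $\displaystyle\int_{B\cap(E\Delta\{\ell\circ\varphi>0\})}|\ell\circ\varphi|\,p_1(x,\cdot)\di\meas\le\delta^2$.
\end{itemize}
We let $\eps_E(x,r)$ be the infimum of the $\delta$ for which a $\delta$-approximation exists, with $\inf\emptyset=1$. We define $\eps^0_E(x,r)\ge\eps_E(x,r)$ in the same way, with the additional requirement $\ell(0)=0$.
\end{definition}

For a subgraph in $\R^k$, the integral in (c) is a weighted squared $L^2$ distance from a hyperplane, as in the $\beta_2$ numbers of \cite{DS93}.

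A $\delta$-approximation restricts to a $\delta'$-approximation for $\delta<\delta'<1/4$, and $\eps_E$, $\eps_E^0$ are upper semicontinuous. If $\dist(x,y)\le r\le1$ and $2r\le\rho\le4r$, then $p_{r^2}(x,\cdot)\le Cp_{\rho^2}(y,\cdot)$ by \eqref{eq:kernel}. Translating and dilating $\varphi$, we obtain in this case
\begin{equation}\label{eq:epschange}
\eps_E(x,r)\le C\eps_E(y,\rho).
\end{equation}
The coefficients also control the $L^1$ distance from the half-space. Indeed, (b) gives
\begin{equation}\label{eq:convex}
\bigl|\vartheta\,\meas(\varphi^{-1}(V))-\mathscr L^k(V)\bigr|\le C\delta\qquad\text{for every convex }V\subset B_{3/2}(0).
\end{equation}
Using this on the slab $\{|\ell|\le\delta\}$, and (c) outside it, we get for $r\le1$, in the normalized space,
\begin{equation}\label{eq:L1}
\meas\bigl(B_1(x)\cap(E\Delta\{\ell\circ\varphi>0\})\bigr)\le C\delta .
\end{equation}

We can now state our main results.

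\begin{theorem}\label{thm:main}
There is $C=C(N)$ with the following property. Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space and let $R>0$ satisfy $KR^2\ge-1$. For a Borel set $E\subset X$ define
\[
J(E):=\frac1R\int_XI(P_{R^2}\chi_E)\di\meas+\int_0^R\!\!\int_X\min\bigl\{\eps_E(x,r)^2,\ I(P_{r^2}\chi_E(x))\bigr\}\di\meas(x)\frac{\di r}{r^2}.
\]
Then, as an inequality in $[0,\infty]$,
\[
C^{-1}\Per(E)\le J(E)\le C\Per(E).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $E$ be a set of locally finite perimeter in an $\RCD(K,N)$ space. For $|D\chi_E|$-a.e.\ $x$,
\[
\int_0^1\biggl[\eps^0_E(x,r)^2+\Bigl(\frac{\meas(E\cap B_r(x))}{\meas(B_r(x))}-\frac12\Bigr)^2\biggr]\frac{\di r}r<\infty,
\]
and $E$ has a unique tangent at $x$, which is a Euclidean half-space. Moreover $\sfa(x,r)=O(r^c)$ as $r\to0$, with $c=c(N)>0$.
\end{corollary}

The uniqueness of the tangent was first proved in \cite{BPS23a}, and its dimension is identified in \cite{BPS23b}. By scaling we assume from now on that $K=-1$ and $R=1$. We shall use twice the following elementary inequality: if two functions $\alpha,\beta$ satisfy $|\alpha-\beta|\le o$, then
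\begin{equation}\label{eq:shift}
\chi_{E\Delta\{\alpha>0\}}|\alpha|\le2\chi_{E\Delta\{\beta>0\}}|\beta|+(4o-|\alpha|)^+ .
\end{equation}
To check it, distinguish the cases $|\alpha|>2o$ and $|\alpha|\le2o$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A $\delta$-approximation at $(x,r)$ with $\delta\ge r$ depends only on $E\cap B_1(x)$. Intersecting $E$ with large balls, we may therefore assume that $\Per(E)<\infty$. Let $\nu=|D\chi_E|$. By \cite{A02} (see also \cite[Section 4]{ABS19}), $\nu$ is asymptotically doubling and is concentrated on the union over $L\in\mathbb N$ of the sets
\[
A_L:=\{x:\ \theta_E(x,r)\ge1/L\ \text{ and }\ \nu(B_{2r}(x))\le L\,h(x,r)\ \text{ for all }r\le1/L\}.
\]

\textbf{Step 1.} Let $L\ge2$, $x\in A_L$, $r\le1/L$ and $y\in B_r(x)$. Then $I(u_{4r^2}(y))\ge c/L$ by \eqref{eq:kernel}. By \eqref{eq:epschange},
\[
\eps_E(x,r)^2\le C_L\fint_{B_r(x)}\min\{\eps_E(y,2r)^2,I(u_{4r^2}(y))\}\di\meas(y).
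\]
Moreover $\nu(A_L\cap B_r(y))\le C_Lh(y,r)$ for every $y$. Fubini's theorem and Theorem~\ref{thm:main} give
\[
\int_{A_L}\int_0^{1/L}\eps_E(x,r)^2\frac{\di r}r\di\nu(x)\le C_LJ(E)<\infty .
\]

\textbf{Step 2.} Fix $x\in A_L$ for which the inner integral is finite. By \eqref{eq:epschange}, $\eps_E(x,r)\to0$. For small $r$ choose a $\delta_r$-approximation $(\varphi_r,\ell_r)$ with $\delta_r=\eps_E(x,r)+r$, and set $o_r=\ell_r(0)$. By (a), the dimension $k$ is the same for comparable small radii, hence for all small radii. Put
\[
F(r):=\frac{\meas(E\cap B_r(x))}{\meas(B_r(x))}-\frac12,\qquad H(o):=\frac{\mathscr L^k(B_1(0)\cap\{y_1+o>0\})}{\mathscr L^k(B_1(0))}-\frac12 .
\]
By (a), \eqref{eq:convex} and \eqref{eq:L1},
\[
|F(\lambda r)-H(o_r/\lambda)|\le C_\lambda\delta_r\qquad\text{for }\lambda\in(0,1].
\]
If $|o_r|\ge\lambda$ along a sequence $r\to0$, then $\theta_E(x,\lambda r)\to0$ along it, which is impossible. So $o_r\to0$. Since $H(0)=0$ and $H'(0)>0$, the choices $\lambda=1$ and $\lambda=1/2$ give, for small $r$,
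\[
|o_r|\le C(|F(r)|+\delta_r),\qquad|F(r)|\le\tfrac23|F(r/2)|+C\delta_r .
\]
Iterating, $|F(r)|\le C\sum_{j\ge0}(2/3)^j\delta_{2^{-j}r}$. Hence $F\in L^2(\di r/r)$ near $0$.

Now replace $\ell_r$ by $\ell^0=\ell_r-o_r$. By \eqref{eq:shift}, the new integral in (c) is at most
\[
2\delta_r^2+\int_B(4|o_r|-|\ell^0\circ\varphi_r|)^+p_1(x,\cdot)\di\meas .
\]
We have $p_1(x,\cdot)\le Ce^{-|\varphi_r|}$, and the region $\{|\varphi_r|>1/(4\delta_r)\}$ contributes at most $C\delta_r^2$. Applying (b) to a cut-off of $(4|o_r|-|\ell^0|)^+e^{-|\cdot|}$, we bound the last integral by $C(o_r^2+\delta_r^2)$. Thus
\[
\eps_E^0(x,r)\le C(|F(r)|+\delta_r).
\]
This proves the integral estimate. It also shows that $\eps^0_E(x,r)\to0$, so every tangent to $E$ at $x$ is a half-space of $\R^k$ with the base point on its boundary.

\textbf{Step 3.} At such a point $\sfa_k(x,r)\to0$, by Proposition~\ref{prop:compact}(i). Let $Z$ be the set of $x\in A_L$ with $\sfa_k(x,r)\to0$ that lie in no $\G_k(r)$. For $x\in Z$ and small $r$, Lemma~\ref{lem:propagation} gives a Borel subset of $B_{2r}(x)\setminus Z$ with measure at least $c_L\nu(B_{2r}(x))$. By the density theorem for asymptotically doubling measures, $Z$ is $\nu$-negligible. At the remaining points, Proposition~\ref{prop:collapse} with $r_2\to0$ gives $\sfa(x,r)=O(r^c)$.
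\end{proof}

It remains to prove Theorem~\ref{thm:main}. We first show that the choice of the map $\varphi$ matters little.

\begin{lemma}\label{lem:polar}
Normalize at $(x,r)$. Let $\varphi$ satisfy (a) with $\delta\le c$, let $\ell$ be unit, and let $v:B\to\R^j$ satisfy $\dis(v;B)\le\delta$. Then $j\ge1$, and there is a unit $\ell'$ on $\R^j$ with $|\ell\circ\varphi-\ell'\circ v|\le C\delta$ on $B$.
\end{lemma}

\begin{proof}
Let $e=\nabla\ell$ and $\rho=1/(4\delta)$. Choose $y_\pm\in B$ with $|\varphi(y_\pm)\mp\rho e|\le\delta$. On $B$, the functions $|\varphi\mp\rho e|$ and $|v-v(y_\pm)|$ are at most $C/\delta$ and differ by at most $3\delta$. Hence
\[
e\cdot\varphi=\frac{|\varphi+\rho e|^2-|\varphi-\rho e|^2}{4\rho}=\frac{|v-v(y_-)|^2-|v-v(y_+)|^2}{4\rho}+O(\delta).
\]
The last quotient is an affine function of $v$. Its gradient has length $|v(y_+)-v(y_-)|/(2\rho)=1+O(\delta^2)$. Normalizing the gradient, while keeping the value at $v(x)$, changes the function by $O(\delta)$ on $v(B)$.
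\end{proof}

\begin{proposition}\label{prop:local}
There is $c_2=c_2(N)\in(0,1)$ such that, for every Borel set $E$, every $x\in X$ and $r\le1$,
\begin{align}
\min\{\eps_E(x,r)^2,I(u_{r^2}(x))\}&\le CD_{2r^2}(x)+C\sfa(x,r)^{c_2},\label{eq:U}\\
D_{r^2/2}(x)&\le C\eps_E(x,r)^2+C\sfa(x,r)^{c_2}.\label{eq:L}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $\eta:=2\sfa(x,r)$ is small. Let $v$ be an $\R^k$-valued $\eta$-chart at $(x,r)$, and adopt the normalization and the notation of Lemma~\ref{lem:transfer}. When $k\ge1$, set
\[
\beta:=\inf_{\ell\text{ unit}}P_1\bigl(\chi_{E\Delta\{\ell\circ v>0\}}|\ell\circ v|\bigr)(x).
\]
Lemmas~\ref{lem:euclid} and~\ref{lem:transfer}(iii) give
\begin{equation}\label{eq:beta}
D_{1/2}(x)\le C\beta+C\eta^c,\qquad\beta\le CD_2(x)+C\eta^c .
\end{equation}

We prove \eqref{eq:U}. If $k=0$, then $f$ is a constant and $\widetilde D_2=(1-2^{-1/2})I(f)$, so $I(u_1(x))\le CD_2(x)+C\eta^c$. If $k\ge1$, let $\delta=\sqrt\beta+\eta^{1/(4N+8)}$. We may assume that $\delta<1/4$. We claim that $\varphi=v|_{B_{1/\delta}(x)}$, together with an almost optimal $\ell$, is a $\delta$-approximation. Condition (c) and the first two conditions in (a) are clear. Lemma~\ref{lem:transfer}(i) with $R=1/\delta$ has error $C\delta^{-N-2}\eta\le C\sqrt\eta\,\delta^{N+2}$, which gives (b). Applied to $g=(\delta-|\cdot-q|)^+$, it also gives the density condition in (a). So $\eps_E(x,r)\le\delta$, and \eqref{eq:U} follows from \eqref{eq:beta}.

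We prove \eqref{eq:L}. We may assume that $\delta:=\eps_E(x,r)+4\eta$ is small. Let $(\varphi,\ell)$ be a $\delta$-approximation and $B=B_{1/\delta}(x)$.

If $|\ell(0)|>2/\delta$, then $\ell\circ\varphi$ has constant sign on $B$ and modulus at least $1/(2\delta)$. By (c) and \eqref{eq:kernel}, $u_1^*(x)\le C\delta^3$. Hence $D_{1/2}(x)\le I(u_1(x))\le C\delta^2$.

If $|\ell(0)|\le2/\delta$, take $\ell'$ from Lemma~\ref{lem:polar}; in particular $k\ge1$. Since $|\ell'\circ v|\le C(1/\delta+\dist(x,\cdot))$, we have $P_1(\chi_{X\setminus B}|\ell'\circ v|)(x)\le C\delta^2$. On $B$ we use \eqref{eq:shift} and (c). With $g=(C\delta-|\ell'|)^+$, Lemma~\ref{lem:transfer}(ii) gives
\[
\beta\le C\delta^2+P_1(g\circ v)(x)\le C\delta^2+Q_1g(0)+C\eta^c\le C\delta^2+C\eta^c .
\]
Now \eqref{eq:L} follows from \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $J=J(E)$, $\sfa_{(t)}=\sfa(\cdot,\sqrt t)$ and $G_t=\min\{\eps_E(\cdot,\sqrt t)^2,I(u_t)\}$, so that
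\[
J=\sigma(1)M(1)+\frac12\int_0^1\int_XG_t\di\meas\,\frac{\di t}{t^{3/2}} .
\]
Let $\kappa$ be as in Proposition~\ref{prop:error} and set $p=c_2\kappa/4$. From $\min\{A,B\}\le A^{\kappa/2}B^{1-\kappa/2}$ and \eqref{eq:I} we get
\begin{equation}\label{eq:min}
\min\{\sfa_{(t)}^{c_2},I(u_t)\}\le C\sfa_{(t)}^{2p}(u_t^*)^{1-\kappa}.
\end{equation}

\textbf{Step 1: the upper bound.} Assume that $\Per(E)<\infty$. By \eqref{eq:U} and \eqref{eq:min},
\[
G_t\le CD_{2t}+C\sfa_{(t)}^p(u_t^*)^{1-\kappa}.
\]
Using \eqref{eq:DM}, \eqref{eq:error} and Proposition~\ref{prop:monotone}, we obtain
\[
J\le CM(1)+C\int_0^2\bigl(M(s)-M(2s)\bigr)\frac{\di s}s+C\sup_{t_0\le1}\overline M(t_0)\le C\Per(E).
\]

From now on we assume that $J<\infty$. Then $\int I(u_t)\di\meas\le J$ for $t\le1$, so $M$ is finite and $\meas(S_t)\le CJ$.

\textbf{Step 2: a rough bound.} We prove that
\begin{equation}\label{eq:rough}
M(t)\le Ct^{-1/8}J\qquad\text{for }t\le1.
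\end{equation}
We claim that for every $\Lambda\ge4$ there is $\epsilon_1=\epsilon_1(N,\Lambda)\le\Lambda^{-2}$ with the following property. If $s\le\epsilon_1$, $y\in S_s$ and $\eps_E(y,\sqrt s)\le\epsilon_1$, then
\begin{equation}\label{eq:slab}
B_{\Lambda\sqrt s/2}(y)\subset S_{\Lambda^2s},\qquad\meas\bigl(S_s\cap B_{\Lambda\sqrt s}(y)\bigr)\le\frac{C_2}\Lambda\,\meas\bigl(B_{\Lambda\sqrt s/2}(y)\bigr),
\end{equation}
where $C_2$ depends only on $N$.

Indeed, take a sequence of configurations with $\epsilon_1\to0$ and normalize at $(y,\sqrt s)$. Along a subsequence the spaces converge to $\R^k$, and the sets converge to $\emptyset$, to $\R^k$, or to a half-space $\{\ell>0\}$ with $\ell$ unit. By the convergence of the heat kernels \cite[Theorem 3.3]{AHT18} and \eqref{eq:kernel}, the heat flows of the sets converge locally uniformly at positive times. Since $y\in S_s$, the limit is a half-space, and its heat flow is $\Phi(\ell/\sqrt{2t})$. For this function the set $S_t$ is the slab $\{|\ell|\le b\sqrt t\}$, where $b=\sqrt2\,\Phi^{-1}(3/4)\in(0.9,1)$. As $b+\Lambda/2<b\Lambda$, both assertions in \eqref{eq:slab} hold far enough along the subsequence. This proves the claim.

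Apply \eqref{eq:slab} at the points of a maximal $\Lambda\sqrt s$-separated subset of $S_s\cap\{\eps_E(\cdot,\sqrt s)\le\epsilon_1\}$. On the rest of $S_s$ we have $G_s\ge c\epsilon_1^2$. Hence $n(s):=\meas(S_s)/\sqrt s$ satisfies
\[
n(s)\le C_2\,n(\Lambda^2s)+\frac{C_\Lambda}{\sqrt s}\int_XG_s\di\meas\qquad\text{for }s\le\epsilon_1.
\]
Fix $\Lambda$ with $C_2\Lambda^{-1/4}\le1/2$. For $s_0>0$ the number $V=\int_{s_0}^1s^{1/8}n(s)\di s/s$ is finite, and the last inequality gives $V\le V/2+CJ$. Letting $s_0\to0$, we find $\int_0^1s^{1/8}n(s)\di s/s\le CJ$. By \eqref{eq:I} and \eqref{eq:tails} with exponent $0$,
\[
M(t)\le C\int_0^t\Bigl(\frac st\Bigr)^{1/4}n(s)\frac{\di s}s\le Ct^{-1/8}J .
\]

\textbf{Step 3: the lower bound.} Let $\eta>0$. By compactness and Proposition~\ref{prop:compact}(i), there is $\delta=\delta(N,\eta)>0$ such that $\sfa(x,\sqrt t)\le\eta$ whenever $t\le\delta$ and $\eps_E(x,\sqrt t)\le\delta$.

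Let $t\le\delta$, and recall that $D_{t/2}\le I(u_t)$. Where $\eps_E(\cdot,\sqrt t)>\delta$, this gives $D_{t/2}\le C_\eta G_t$. Elsewhere we combine it with \eqref{eq:L} and \eqref{eq:min}. In both cases
\[
D_{t/2}\le C_\eta G_t+C\eta^p\,\sfa_{(t)}^p(u_t^*)^{1-\kappa}.
\]
For $\delta<t\le1$ we simply use $\int D_{t/2}\di\meas\le J$. By the monotonicity of $M$, \eqref{eq:DM} and \eqref{eq:error}, for every $t_0\le1$,
\[
M(t_0)\le M(1/2)+C\int_{t_0}^1\int_XD_{t/2}\di\meas\,\frac{\di t}{t^{3/2}}\le C_\eta J+C_3\eta^p\,\overline M(t_0),
\]
where $C_3$ depends only on $N$.

Set $M^*(t):=\sup_{s\le t}(s/t)^{1/8}M(s)$, which is finite by \eqref{eq:rough}. For $s\le t\le1$,
\[
(s/t)^{1/8}\,\overline M(s)\le8(s/t)^{1/8}M^*(s)\le8M^*(t).
\]
Therefore $M^*(t)\le C_\eta J+8C_3\eta^pM^*(t)$. Choosing $\eta$ with $8C_3\eta^p\le1/2$, we conclude that $M(t)\le CJ$ for all $t\le1$. By Proposition~\ref{prop:monotone}, $\Per(E)\le CJ$.
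\end{proof}

\appendix
\section{Optimality of the exponent}\label{sec:app}

\begin{proposition}
There is a set $E\subset\R^2$ of locally finite, nonzero perimeter such that, for $|D\chi_E|$-a.e.\ $x$,
\[
\int_0^1\eps_E(x,r)^q\frac{\di r}r=\infty\qquad\text{for every }q\in(0,2).
\]
\end{proposition}

\begin{proof}
Let $\psi$ be a compactly supported orthonormal wavelet of class $C^2$, see \cite{D92}. It is orthogonal to affine functions. Set
\[
f(t):=\sum_{j\ge2}\alpha_j2^{-j}\sum_{i\in\mathbb Z}\psi(2^jt-i),\qquad\alpha_j:=\frac1{\sqrt j\,\log j}.
\]
Since $\sum\alpha_j^2<\infty$, the wavelet characterization of Sobolev spaces gives $f\in W^{1,2}_{\rm loc}(\R)$. So the subgraph $E$ of $f$ has locally finite perimeter, and $|D\chi_E|$-a.e.\ point has the form $x=(t,f(t))$ with $f$ differentiable at $t$.

For every affine $g$ we have $\int(f-g)\,\psi(2^j\cdot-i)=\alpha_j4^{-j}$. For $r$ comparable to $2^{-j}$, with a large enough fixed ratio, this gives
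\begin{equation}\label{eq:wavelet}
\int_{t-r}^{t+r}|f-g|\ge c\,\alpha_jr^2 .
\end{equation}
Fix $x$ as above and let $L=2+2|f'(t)|$. Suppose that $E$ has a $\delta$-approximation at $(x,r)$, with $\delta$ and $r$ small. By Lemma~\ref{lem:polar}, applied to the identity map, and by (c), there is a half-plane $H$ with
\[
\mathscr L^2\bigl((E\Delta H)\cap B_{Lr}(x)\bigr)\le C_L\delta r^2 .
\]
In this ball $\partial H$ must be close to the tangent line to the graph at $x$. Hence $H$ is the subgraph of an affine function $g$, and the graphs of $f$ and $g$ over $[t-r,t+r]$ lie in $B_{Lr}(x)$. Comparing with \eqref{eq:wavelet}, we obtain $\eps_E(x,r)\ge c_L\alpha_j$ for all small $r$. We conclude because $\sum\alpha_j^q=\infty$ for $q<2$.
\end{proof}

Step 1 in the proof of Corollary~\ref{cor:main} works for any exponent. Intersecting this example with a ball thus shows that the upper bound in Theorem~\ref{thm:main} also fails if $\eps_E^2$ is replaced by $\eps_E^q$ with $q<2$.

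\begin{thebibliography}{BPS23b}

\bibitem[A02]{A02} \textsc{L. Ambrosio:} \textit{Fine properties of sets of finite perimeter in doubling metric measure spaces.} Set-Valued Anal., {\bf 10} (2002), 111--128.

\bibitem[ABS19]{ABS19} \textsc{L. Ambrosio, E. Bru\`e, D. Semola:} \textit{Rigidity of the $1$-Bakry-\'Emery inequality and sets of finite perimeter in RCD spaces.} Geom. Funct. Anal., {\bf 29} (2019), 949--1001.

\bibitem[AH18]{AH18} \textsc{L. Ambrosio, S. Honda:} \textit{Local spectral convergence in $\RCD^*(K,N)$ spaces.} Nonlinear Anal., {\bf 177} (2018), 1--23.

\bibitem[AHT18]{AHT18} \textsc{L. Ambrosio, S. Honda, D. Tewodrose:} \textit{Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces.} Ann. Global Anal. Geom., {\bf 53} (2018), 97--119.

\bibitem[AS18]{AS18} \textsc{J. Azzam, R. Schul:} \textit{An analyst's traveling salesman theorem for sets of dimension larger than one.} Math. Ann., {\bf 370} (2018), 1389--1476.

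\bibitem[BGL15]{BGL15} \textsc{D. Bakry, I. Gentil, M. Ledoux:} \textit{On Harnack inequalities and optimal transportation.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5), {\bf 14} (2015), 705--727.

\bibitem[BL96]{BL96} \textsc{D. Bakry, M. Ledoux:} \textit{L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator.} Invent. Math., {\bf 123} (1996), 259--281.

\bibitem[BBJ17]{BBJ17} \textsc{M. Barchiesi, A. Brancolini, V. Julin:} \textit{Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality.} Ann. Probab., {\bf 45} (2017), 668--697.

\bibitem[BHS23]{BHS23} \textsc{D. Bate, M. Hyde, R. Schul:} \textit{Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions.} arXiv:2306.12933.

\bibitem[BPS23a]{BPS23a} \textsc{E. Bru\`e, E. Pasqualetto, D. Semola:} \textit{Rectifiability of the reduced boundary for sets of finite perimeter over $\RCD(K,N)$ spaces.} J. Eur. Math. Soc., {\bf 25} (2023), 413--465.

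\bibitem[BPS23b]{BPS23b} \textsc{E. Bru\`e, E. Pasqualetto, D. Semola:} \textit{Constancy of the dimension in codimension one and locality of the unit normal on $\RCD(K,N)$ spaces.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5), {\bf 24} (2023), arXiv:2109.12585.

\bibitem[CC96]{CC96} \textsc{J. Cheeger, T. H. Colding:} \textit{Lower bounds on Ricci curvature and the almost rigidity of warped products.} Ann. of Math. (2), {\bf 144} (1996), 189--237.

\bibitem[D92]{D92} \textsc{I. Daubechies:} \textit{Ten lectures on wavelets.} SIAM, 1992.

\bibitem[DS93]{DS93} \textsc{G. David, S. Semmes:} \textit{Analysis of and on uniformly rectifiable sets.} Amer. Math. Soc., 1993.

\bibitem[DG55]{DG55} \textsc{E. De Giorgi:} \textit{Nuovi teoremi relativi alle misure $(r-1)$-dimensionali in uno spazio ad $r$ dimensioni.} Ricerche Mat., {\bf 4} (1955), 95--113.

\bibitem[DPM21]{DPM21} \textsc{N. De Ponti, A. Mondino:} \textit{Sharp Cheeger-Buser type inequalities in $\RCD(K,\infty)$ spaces.} J. Geom. Anal., {\bf 31} (2021), arXiv:1902.03835.

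\bibitem[E15]{E15} \textsc{R. Eldan:} \textit{A two-sided estimate for the Gaussian noise stability deficit.} Invent. Math., {\bf 201} (2015), 561--624.

\bibitem[FTV25]{FTV25} \textsc{I. Fleschler, X. Tolsa, M. Villa:} \textit{Carleson's $\eps^2$ conjecture in higher dimensions.} Invent. Math. (2025).

\bibitem[G13]{G13} \textsc{N. Gigli:} \textit{The splitting theorem in non-smooth context.} arXiv:1302.5555.

\bibitem[G18]{G18} \textsc{N. Gigli:} \textit{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below.} Mem. Amer. Math. Soc., {\bf 251} (2018).

\bibitem[GT21]{GT21} \textsc{N. Gigli, L. Tamanini:} \textit{Second order differentiation formula on $\RCD^*(K,N)$ spaces.} J. Eur. Math. Soc., {\bf 23} (2021), arXiv:1802.02463.

\bibitem[HVV23]{HVV23} \textsc{M. Hyde, M. Villa, I. Y. Violo:} \textit{Ricci curvature bounded below and uniform rectifiability.} arXiv:2311.09907.

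\bibitem[JTV21]{JTV21} \textsc{B. Jaye, X. Tolsa, M. Villa:} \textit{A proof of Carleson's $\eps^2$-conjecture.} Ann. of Math. (2), {\bf 194} (2021), 97--161.

\bibitem[JLZ16]{JLZ16} \textsc{R. Jiang, H. Li, H. Zhang:} \textit{Heat kernel bounds on metric measure spaces and some applications.} Potential Anal., {\bf 44} (2016), 601--627.

\bibitem[J90]{J90} \textsc{P. W. Jones:} \textit{Rectifiable sets and the traveling salesman problem.} Invent. Math., {\bf 102} (1990), 1--15.

\bibitem[KW11]{KW11} \textsc{V. Kapovitch, B. Wilking:} \textit{Structure of fundamental groups of manifolds with Ricci curvature bounded below.} arXiv:1105.5955.

\bibitem[MMS16]{MMS16} \textsc{N. Marola, M. Miranda Jr., N. Shanmugalingam:} \textit{Characterizations of sets of finite perimeter using heat kernels in metric spaces.} Potential Anal., {\bf 45} (2016), arXiv:1405.0186.

\bibitem[MN19]{MN19} \textsc{A. Mondino, A. Naber:} \textit{Structure theory of metric measure spaces with lower Ricci curvature bounds.} J. Eur. Math. Soc., {\bf 21} (2019), 1809--1854.

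\bibitem[R12]{R12} \textsc{T. Rajala:} \textit{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm.} J. Funct. Anal., {\bf 263} (2012), 896--924.

\bibitem[T15]{T15} \textsc{X. Tolsa:} \textit{Characterization of $n$-rectifiability in terms of Jones' square function: part I.} Calc. Var. Partial Differential Equations, {\bf 54} (2015), 3643--3665.

\end{thebibliography}
\end{document}
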